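\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Non-vanishing to every modulus]{Non-vanishing of Dirichlet $L$-functions over $\F_q(T)$ to every modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

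\begin{abstract}
We prove that, over any fixed finite field, $100\%$ of the primitive Dirichlet $L$-functions to a modulus $Q\in\F_q[T]$ are non-zero at the central point as $\deg Q\to\infty$. There is no average over $Q$ and no condition on its factorization, and the centre may be replaced by any given point of the critical line. As an application, the rank of a constant abelian variety over a cyclotomic function field is negligible compared with the degree of the field. The proof shows that the mollified $L$-values of a character and of a few of its Galois conjugates are asymptotically uncorrelated.
\end{abstract}
\maketitle

\section{Introduction}
The non-vanishing of Dirichlet $L$-functions at the centre of the critical strip has been studied since Chowla \cite{Chowla}, to whom one attributes the conjecture that
\[
L(1/2,\chi)\neq 0
\]
for every primitive character $\chi$. A basic test case is the family of all primitive characters to one large modulus. Here Iwaniec--Sarnak \cite{IS} proved non-vanishing for a proportion $1/3-o(1)$, and Durkan--Pearce-Crump \cite{DPC} recently reached $3/8-o(1)$ for general moduli. Such results compare the first and second moments of $L(1/2,\chi)M(\chi)$, where $M$ is a short Dirichlet polynomial, the \emph{mollifier}. The proportion is dictated by the admissible length of $M$, and to reach $100\%$ in this way one would need mollifiers of arbitrary length.

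Now let $\F_q$ be a finite field of characteristic $p$. For a monic $Q\in\F_q[T]$, let $\cX(Q)$ be the set of primitive characters modulo $Q$ and let $\varphi^*(Q)$ be its cardinality. Writing $|a|=q^{\deg a}$, we put
\[
L(s,\chi):=\sum_{a\text{ monic}}\frac{\chi(a)}{|a|^s},\qquad \chi\in\cX(Q).
\]
This is a polynomial in $q^{-s}$. The literal analogue of Chowla's conjecture is false, by work of Li \cite{Li} and Donepudi--Li \cite{DL}. What the philosophy of Katz--Sarnak \cite{KS} predicts is the density form of the conjecture: for fixed $q$,
\begin{equation}\label{eq:conj}
\#\{\chi\in\cX(Q):L(1/2,\chi)=0\}=o(\varphi^*(Q)),\qquad \deg Q\to\infty.
\end{equation}
The central values now have a property with no known counterpart over $\Q$: they are algebraic numbers, so that their vanishing is preserved by Galois conjugation. One may ask whether this can take the place of a long mollifier.

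\subsection{Previous approaches to non-vanishing}
We are not aware of a proof of (\ref{eq:conj}) in the literature for any value of $q$. Three lines of work bear on it.

\subsubsection{Low-lying zeros}
Since the Riemann hypothesis is available, one can bound the number of central zeros by the one-level density. For prime moduli this statistic was computed by Andrade--Miller--Pratt--Trinh \cite{AMPT}, following Hughes--Rudnick \cite{HR}. The classical range $(-2,2)$ for the Fourier support yields non-vanishing for half of the characters. For squarefree moduli and large $q$, see also the one-level density theorem of Sawin \cite{Sawin}. Any bounded range of support leaves a positive proportion of the family undecided.

\subsubsection{Characters of fixed order}
Koymans--Pagano--Shusterman \cite{KPS} obtained $100\%$ non-vanishing for a family of imaginary quadratic characters by a $2$-adic method. Shen \cite{Shen} extended this to the quadratic characters of any global function field of odd characteristic. For higher orders, David--Florea--Lal\'in \cite{DFL} obtained a positive proportion. In these families the order is fixed and the modulus varies, and they make up a vanishing part of the sets $\cX(Q)$.

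\subsubsection{Averages over Galois orbits}
Rohrlich \cite{Rohrlich} proved non-vanishing for twists of an elliptic curve by computing a first moment over each Galois orbit of characters. Chinta \cite{Chinta} combined this with a mollifier; see \cite{KMN,PT} for later developments. These arguments need orbits whose size is a power of the conductor. Over $\F_q(T)$ this fails for very natural moduli. If
\begin{equation}\label{eq:examples}
Q=T^n\qquad\text{or}\qquad Q=T^{q^d}-T,
\end{equation}
then the group $(\F_q[T]/Q)^\times$ has exponent $O(\deg Q)$, so \emph{every} orbit has only $O(\log|Q|)$ elements.

\subsection{Short Galois averages}
In this paper we prove (\ref{eq:conj}) for every $q$ and every sequence of moduli. Informally, the mechanism is as follows. With a mollifier of small fixed length one has
\[
L(1/2,\chi)M(\chi)=1+R(\chi),
\]
where $R$ is bounded in mean square over $\cX(Q)$. We single out one Galois conjugation $\chi\mapsto\chi^\kappa$ which fixes the central point and is close to raising $\chi$ to a fixed prime exponent. We then show that the average of $R$ over the $K$ conjugates $\chi,\chi^\kappa,\ldots,\chi^{\kappa^{K-1}}$ has mean square $O(1/K)$. This average equals $-1$ whenever $L(1/2,\chi)=0$. It therefore suffices to let $K$ tend to infinity, however slowly.

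\subsubsection{Statement of results}
Let $\omega(Q)$ denote the number of monic irreducible factors of $Q$, counted without multiplicity.

\begin{theorem}\label{thm:main}
Let $q$ be a prime power and let $s$ be a complex number with $\Re s=1/2$. For every monic $Q\in\F_q[T]$ of degree $n\geq1$ we have
\[
\#\{\chi\in\cX(Q):L(s,\chi)=0\}\ll_{q,s}\frac{\varphi^*(Q)}{\log(2n/\omega(Q))}.
\]
In particular, as $n\to\infty$ the proportion of vanishing is $O(1/\log\log n)$ for all $Q$, and $O(1/\log n)$ when $Q$ is a prime power.
\end{theorem}

Let $K_Q$ be the cyclotomic function field obtained by adjoining the $Q$-torsion of the Carlitz module to $\F_q(T)$. Its degree is $\varphi(Q)=\#(\F_q[T]/Q)^\times$.

\begin{corollary}\label{cor:rank}
With $s$, $Q$ and $n$ as above,
\begin{equation}\label{eq:avord}
\sum_{\substack{\chi\bmod Q\\ \chi\neq\mathbf{1}}}\ord_{z=s}L(z,\chi)\ll_{q,s}\frac{\varphi(Q)}{\sqrt{\log(2n/\omega(Q))}}.
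\end{equation}
Consequently, for every abelian variety $E$ over $\F_q$,
\[
\rank E(K_Q)=o([K_Q:\F_q(T)]),\qquad \deg Q\to\infty.
\]
\end{corollary}

\begin{remark}
The even characters form a proportion $1/(q-1)+o(1)$ of $\cX(Q)$, so Theorem \ref{thm:main} applies to them separately. For $Q=T^n$ these are the characters which detect short intervals. The theorem also gives simultaneous non-vanishing at any finite set of points of the critical line.
\end{remark}

\begin{remark}
Over $\Q$ and for prime moduli, the correlations of $L(1/2,\chi^a)$ and $L(1/2,\chi^b)$ were computed by Fouvry--Kowalski--Michel \cite{FKM} and mollified by Berta--zur Verth \cite{BzV}. Propositions \ref{prop:B} and \ref{prop:D} below are estimates of this kind for arbitrary moduli in $\F_q[T]$. It is essential for us that the length of the mollifier does not shrink as the exponent grows.
\end{remark}

\begin{remark}
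We do not expect the rate in Theorem \ref{thm:main} to be sharp. When most characters have very large order, as for irreducible $Q$, the method of \cite{Chinta} should give more; our point is that moduli such as (\ref{eq:examples}) are no exception. The argument says nothing about families of characters of bounded order, or about Dirichlet $L$-functions over $\Q$.
\end{remark}

\section{Recollections on characters and mollifiers}\label{sec:recoll}
This section fixes the notation and puts the mollified $L$-value in the form that we need. The techniques are standard, and we refer to \cite[Ch.\ 4]{Rosen} for background.

\subsection{Conventions}
Put $A=\F_q[T]$. We write $\cM$ for the set of monic polynomials and $\cP_j$ for the space of polynomials of degree at most $j$. The letter $P$ denotes a monic irreducible polynomial, and divisors are taken to be monic.

We fix $s$ with $\Re s=1/2$ and put $u=q^{-s}$, so that $u^{-1}=q\bar u$. Implied constants depend only on $q$ and $s$. We may assume that $n=\deg Q$ is large and that $\cX(Q)$ is non-empty, and we write $\langle\,\cdot\,\rangle$ for the average over $\chi\in\cX(Q)$. Put
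\[
\omega=\omega(Q),\qquad \lambda=n/\omega,\qquad \theta=1/200.
\]
As $\omega\ll n/\log n$, we have $\log n\ll\lambda\leq n$.

We write $X\lesssim Y$ if $|X|\leq(n\lambda^\omega)^CY$ for a constant $C=C(q,s)$. Since $\varphi^*(P)=|P|-2$ and $\varphi^*(P^e)=|P|^e(1-|P|^{-1})^2$ for $e\geq2$, we have
\begin{equation}\label{eq:phistar}
|Q|\leq4^\omega\varphi^*(Q)\lesssim\varphi^*(Q).
\end{equation}
Note that $\log(n\lambda^\omega)=o(n\lambda^{-3/4})$ and $n\lambda^{-3/4}\geq n^{1/4}$. Hence for any fixed $c>0$,
\begin{equation}\label{eq:negligible}
1\leq k\leq\lambda^{1/4}\quad\text{and}\quad X\lesssim q^{-cn/k^3}\qquad\Longrightarrow\qquad X\ll 1/n.
\end{equation}

\subsection{Orthogonality for primitive characters}
For $y$ prime to $Q$ one has
\begin{equation}\label{eq:orth}
\sum_{\chi\in\cX(Q)}\chi(y)=\sum_{\substack{d\mid Q\\ y\equiv1\bmod d}}\mu(Q/d)\varphi(d).
\end{equation}

\begin{lemma}\label{lem:orth}
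Let $\beta$ be a complex function supported on the $a\in\cM$ which are prime to $Q$ and have degree at most $(1-\theta)n$. Put $F(\chi)=\sum_a\beta(a)\chi(a)$ and $\|\beta\|^2=\sum_a|\beta(a)|^2$. If $\nu\geq1$ is prime to $\varphi(Q)$, then
\[
\langle F(\chi^\nu)\overline{F(\chi)}\rangle=\sum_{\substack{d\mid Q\\ \deg d>(1-\theta/2)n}}\frac{\mu(Q/d)\varphi(d)}{\varphi^*(Q)}\sum_{a^\nu\equiv b\bmod d}\beta(a)\overline{\beta(b)}+O\Big(\frac{\|\beta\|^2}{n}\Big).
\]
In particular $\langle|F|^2\rangle\ll\|\beta\|^2$.
\end{lemma}
\begin{proof}
By (\ref{eq:orth}) the formula is exact if all $d\mid Q$ are included. Suppose that $\deg d\leq(1-\theta/2)n$. Each class modulo $d$ contains at most $\max(1,q^{(1-\theta)n+1}/|d|)$ elements of the support of $\beta$, and $y\mapsto y^\nu$ permutes $(A/d)^\times$. By Cauchy--Schwarz, $\varphi(d)$ times the inner sum is therefore at most $q^{(1-\theta/2)n+1}\|\beta\|^2$ in absolute value. There are $2^\omega$ divisors with $\mu(Q/d)\neq0$, so the formula follows from (\ref{eq:phistar}) and (\ref{eq:negligible}).

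If $\nu=1$, the inner sum equals $\|\beta\|^2$ for each remaining $d$. The coefficients $\mu(Q/d)\varphi(d)/\varphi^*(Q)$ add up to $1$ over all $d\mid Q$, and hence to $1+O(1/n)$ over the remaining ones.
\end{proof}

\subsection{The mollified functional equation}
Fix smooth compactly supported functions $w,V,W:\R\to[0,1]$ such that:
\begin{itemize}
\item $w=1$ on $[0,\theta/2]$ and $w=0$ on $[\theta,\infty)$;
\item $V=1$ on $[0,1-4\theta]$ and $V=0$ on $[1-2\theta,\infty)$;
\item $W(x)=1-V(1-x)$ on $[0,1]$ and $W=0$ on $[4\theta,\infty)$.
\end{itemize}
For $r\geq0$ put $W_r(x)=W(x+(r+1)/n)$. For $f=V$ or $f=W_r$ define
\[
L_f(\chi)=\sum_{a\in\cM}f\Big(\frac{\deg a}{n}\Big)\frac{\chi(a)}{|a|^s},\qquad
M(\chi)=\sum_{m\in\cM}w\Big(\frac{\deg m}{n}\Big)\frac{\mu(m)\chi(m)}{|m|^s}.
\]

Let $\psi$ be a non-trivial additive character of $\F_q$. For $y\in A/Q$, let $\Psi(y)$ be the value of $\psi$ on the coefficient of $T^{n-1}$ in the representative of $y$ of degree less than $n$. Then $(\xi,y)\mapsto\Psi(\xi y)$ is a perfect pairing on $A/Q$. For $\chi\in\cX(Q)$ the normalized Gauss sum $\epsilon(\chi)$ has absolute value $1$ and satisfies
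\begin{equation}\label{eq:gauss}
\sum_{y\bmod Q}\chi(y)\Psi(\xi y)=|Q|^{1/2}\epsilon(\chi)\bar\chi(\xi)\qquad\text{for all }\xi\in A.
\end{equation}

\begin{lemma}\label{lem:afe}
There are constants $\gamma_{r,t}$, for $r\geq0$ and $t\in\F_q^\times$, with $|\gamma_{r,t}|=q^{-(r+1)/2}$ and such that for all $\chi\in\cX(Q)$,
\begin{equation}\label{eq:afe}
L(s,\chi)M(\chi)=1+B(\chi)+D(\chi),
\end{equation}
where
\[
B(\chi):=L_V(\chi)M(\chi)-1,\qquad
D(\chi):=\epsilon(\chi)\sum_{r,t}\gamma_{r,t}\,\bar\chi(t)\,\overline{L_{W_r}(\chi)}\,M(\chi).
\]
\end{lemma}
\begin{proof}
Let $c_j(\chi)$ be the sum of $\chi$ over the monic polynomials of degree $j$. It vanishes for $j\geq n$, so that
\[
L(s,\chi)=L_V(\chi)+\sum_{j=0}^{n-1}W\Big(\frac{n-j}{n}\Big)c_j(\chi)u^j.
\]
Put $h=n-j$. The polynomials of degree less than $j$ and those of degree less than $h$ are each other's annihilators under $\Psi$. Fourier inversion and (\ref{eq:gauss}) thus give
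\[
c_j(\chi)=q^{n/2-h}\epsilon(\chi)\sum_{\deg\xi<h}\bar\chi(\xi)\Psi(-\xi T^j).
\]
Write $\xi=ta$ with $t\in\F_q^\times$ and $a$ monic of degree $i=h-1-r$. Then $\Psi(-\xi T^j)$ equals $\psi(-t)$ if $r=0$ and $1$ otherwise; call this value $\psi_r(t)$. Moreover
\[
q^{n/2-h}u^j=q^{n/2-1-r}u^{n-1-r}\,\bar u^{\,i},\qquad W(h/n)=W_r(i/n).
\]
The lemma follows with $\gamma_{r,t}=q^{n/2-1-r}u^{n-1-r}\psi_r(t)$.
\end{proof}

To bound $B$ and $D$ we expand the smooth weights into exponentials, as in \cite[Appendix D]{GT}.

\begin{lemma}\label{lem:meansq}
Let $f=V$ or $f=W_r$, and for $a\in\cM$ put
\[
\beta_f(a)=|a|^{-s}\sum_{m\mid a}\mu(m)\,w\Big(\frac{\deg m}{n}\Big)f\Big(\frac{\deg(a/m)}{n}\Big).
\]
Then $\|\beta_f\|\ll1$, uniformly in $r$. Consequently $\langle|B|^2\rangle\ll1$ and $\langle|D|^2\rangle\ll1$.
\end{lemma}
\begin{proof}
Fourier inversion applied to $e^xw(x)$ gives
\[
w(x)=\int_\R\tilde w(t)e^{-(1+it)x}dt
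\]
with $\tilde w$ rapidly decreasing. The same holds for $f$, and $|\widetilde{W}_r|\leq|\widetilde W|$. For real $t_1,t_2$ put $z_j=e^{-(1+it_j)/n}$ and
\[
g(a)=\sum_{m\mid a}\mu(m)z_1^{\deg m}z_2^{\deg(a/m)}.
\]
This function is multiplicative, and $|g(P^e)|\leq|z_1^d-z_2^d|$ when $\deg P=d$ and $e\geq1$. There are at most $q^d/d$ primes of degree $d$, so
\begin{align*}
\sum_{a\in\cM}\frac{|g(a)|^2}{|a|}&\leq\exp\Big(2\sum_{d\geq1}\frac{|z_1^d-z_2^d|^2}{d}\Big)\\
&=\Big(\frac{|1-z_1\bar z_2|^2}{(1-|z_1|^2)(1-|z_2|^2)}\Big)^2\ll(1+|t_1-t_2|)^4.
\end{align*}
Minkowski's inequality now yields
\[
\|\beta_f\|\ll\iint|\tilde w(t_1)\tilde f(t_2)|(1+|t_1-t_2|)^2dt_1dt_2\ll1.
\]
We have $L_f(\chi)M(\chi)=\sum_a\beta_f(a)\chi(a)$, and $\beta_f$ is supported in degrees at most $(1-\theta)n$. Hence $\langle|L_fM|^2\rangle\ll1$ by Lemma \ref{lem:orth}. This gives the bound for $B$. It also gives the bound for $D$, because $|\overline{L_{W_r}}M|=|L_{W_r}M|$ and $\sum_{r,t}|\gamma_{r,t}|\ll1$.
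\end{proof}

\section{The Galois average}\label{sec:galois}
The goal of this section is to show that each of $B$ and $D$ is nearly orthogonal to its own translates under a suitable Galois conjugation. For $B$ this reduces to the statement that a power of a polynomial of small degree rarely has small degree modulo $Q$. For $D$ it reduces to a bound for correlations of Gauss sums.

The zeros of $\sum_jc_j(\chi)X^j$ are algebraic, so Theorem \ref{thm:main} is trivial when $u$ is transcendental. From now on we assume that $u$ is algebraic.

\subsection{The choice of conjugation}
We would like to raise characters to a fixed prime exponent $\ell$. This is not a Galois conjugation when $\ell\mid\varphi(Q)$, but the defect is confined to a very small group. Let $G=(A/Q)^\times$ and let $G_\ell$ be its Sylow $\ell$-subgroup. For $P^e\,\|\,Q$ let $g_P$ be the order of the Sylow $\ell$-subgroup of $(A/P^e)^\times$.

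\begin{lemma}\label{lem:kappa}
There is a prime $\ell\equiv1\bmod p$, depending only on $q$ and $s$, and for each $Q$ a positive integer $\kappa\equiv1\bmod p$ prime to $\varphi(Q)$, with the following properties.
\begin{enumerate}
\item The map $\chi\mapsto\chi^\kappa$ permutes $\cX(Q)$, and $L(s,\chi)=0$ implies $L(s,\chi^\kappa)=0$.
\item The map $y\mapsto y^\kappa$ is the identity on $G_\ell$, and it agrees with $y\mapsto y^\ell$ on the elements of $G$ of order prime to $\ell$.
\item We have $|G_\ell|=\prod_{P\mid Q}g_P\lesssim1$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the Kronecker--Weber theorem there is a multiple $m_0$ of $p$ such that $\Q(\zeta_{m_0})$ contains the maximal abelian subfield of $\Q(u)$. Choose a prime $\ell\equiv1\bmod m_0$; it is odd. Write $N=m_0\varphi(Q)=\ell^\alpha N'$ with $\ell\nmid N'$, and choose $\kappa$ with
\[
\kappa\equiv1\bmod\ell^\alpha,\qquad\kappa\equiv\ell\bmod N'.
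\]
Then $\kappa$ is prime to $N$ and (2) holds.

Since $\kappa\equiv1\bmod m_0$, the automorphism $\zeta_N\mapsto\zeta_N^\kappa$ of $\Q(\zeta_N)$ is trivial on $\Q(\zeta_N)\cap\Q(u)$. It therefore extends to an automorphism of $\Q(\zeta_N,u)$ fixing $u$. The extension sends $L(s,\chi)=\sum_jc_j(\chi)u^j$ to $L(s,\chi^\kappa)$, which proves (1).

Finally, $g_P$ is the $\ell$-part of $q^{\deg P}-1$. For $d\geq1$ we have
\[
v_\ell(q^d-1)\leq v_\ell(q^{(\ell-1)d}-1)=v_\ell(q^{\ell-1}-1)+v_\ell(d),
\]
so $g_P\leq q^\ell\deg P$. The inequality of arithmetic and geometric means gives $\prod_{P\mid Q}\deg P\leq\lambda^\omega$, and (3) follows.
\end{proof}

We fix such $\ell$ and $\kappa$. In Propositions \ref{prop:B} and \ref{prop:D} and Lemmas \ref{lem:K} and \ref{lem:lift} we use the notation
\begin{equation}\label{eq:knu}
k=\ell^i,\qquad\nu=\kappa^i,\qquad p^\sigma\,\|\,k-1,\qquad\text{where }i\geq1\text{ and }k\leq\lambda^{1/4}.
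\end{equation}
Thus $k\geq3$ and $k\equiv\nu\equiv1\bmod p$. If $y_\ell$ is the component of $y\in G$ in $G_\ell$, then
\begin{equation}\label{eq:nuk}
y^\nu=y_\ell^{1-k}\,y^k,\qquad y^{\nu-1}=(y/y_\ell)^{k-1}.
\end{equation}

\subsection{Powers of polynomials of small degree}
We begin with a count of roots, which has to allow for inseparability.

\begin{lemma}\label{lem:roots}
Let $k\geq2$ and $p^\sigma\,\|\,k-1$. The units $y$ modulo $P^e$ with a given value of $y^{k-1}$ lie in fewer than $k$ classes modulo $P^{\lceil e/p^\sigma\rceil}$.
\end{lemma}
\begin{proof}
Write $k-1=p^\sigma k_1$. The ratio $z$ of two such units satisfies $(z^{k_1}-1)^{p^\sigma}\equiv0\bmod P^e$, and hence $z^{k_1}\equiv1\bmod P^{\lceil e/p^\sigma\rceil}$. By Hensel's lemma this congruence has at most $k_1$ solutions.
\end{proof}

The next lemma is the main counting step. In the spirit of Weyl differencing, we linearize the map $a\mapsto a^k$, here by interpolating it along lines.

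\begin{lemma}\label{lem:lines}
Let $k\geq3$ with $k\equiv1\bmod p$, let $d\in\cM$, and let $\zeta$ be a unit modulo $d$. Let $h>0$ and let $j$ be an integer with $h\leq j\leq\deg d-h$. Let $\cB$ be the set of $a\in\cP_j$ prime to $d$ such that $\zeta a^k$ is congruent modulo $d$ to an element of $\cP_j$. Then
\[
|\cB|\ll k^{\omega(d)}q^{\,j-h/(16k^3)}.
\]
\end{lemma}
\begin{proof}
Put $t=\lfloor h/(16k^3)\rfloor$ and $S=k^2t$, so that $S\leq h/(16k)$. We may assume that $t\geq1$ and $|\cB|\geq2kq^{j-t}$, as otherwise there is nothing to prove. All congruences in the first three steps are modulo $d$.

\emph{Step 1: lines.} Let $a\in\cB$ and $0\neq b\in\cP_{j-t}$. Call the pair $(a,b)$ \emph{good} if $a+b\cP_t$ contains at least $k+1$ elements of $\cB$. For each $b$, the space $\cP_j$ is the union of $q^{j-t}$ cosets of $b\cP_t$. Those containing at most $k$ elements of $\cB$ account for at most half of $\cB$. So at least half of all pairs are good. It follows that at least a third of the $a\in\cB$ form a good pair with at least a quarter of the $b$. Fix such an $a$.

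\emph{Step 2: interpolation.} If $(a,b)$ is good, there are distinct $x_0=0,x_1,\ldots,x_k$ in $\cP_t$ with
\[
\zeta(a+x_ib)^k\equiv y_i\in\cP_j,\qquad 0\leq i\leq k.
\]
Regard this as a linear system for the coefficients of the polynomial $\zeta(a+Xb)^k$. Its Vandermonde determinant $\Delta$ is non-zero, and $\Delta$ and all cofactors have degree at most $\binom{k+1}{2}t\leq S$. The coefficient of $X$ is $k\zeta a^{k-1}b=\zeta a^{k-1}b$. By Cramer's rule, $\Delta\zeta a^{k-1}b$ is congruent to an element of $\cP_{j+S}$.

There are at most $q^{2kt}$ possibilities for $\Delta$. So for one of them the subspace
\[
U=\{b\in\cP_{j-t}:\ \Delta\zeta a^{k-1}b\text{ is congruent to an element of }\cP_{j+S}\}
\]
has codimension at most $2kt+2<S$ in $\cP_{j-t}$.

\emph{Step 3: a small fraction.} Choose a non-zero $b_0\in U\cap\cP_S$, and let $g_0\in\cP_{j+S}$ be congruent to $\Delta\zeta a^{k-1}b_0$. We claim that $g_0\in\cP_{4S}$.

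Suppose not, and put $m=j+S-\deg g_0$, so that $0\leq m<j-3S$. Then $b_0\cP_{m+S}\subset\cP_{j-t}$. The space $\{x\in\cP_{m+S}:b_0x\in U\}$ has codimension less than $S$ in $\cP_{m+S}$, so it contains some $x\notin\cP_m$. Now $g_0x$ is congruent to an element of $\cP_{j+S}$, while
\[
j+S<\deg(g_0x)\leq j+2S<\deg d.
\]
This is impossible, and the claim follows.

\emph{Step 4: counting.} With $v=\Delta b_0$, we have shown that at least a third of the $a\in\cB$ satisfy
\[
v\zeta a^{k-1}\equiv g_0\bmod d\qquad\text{for some }0\neq v\in\cP_{2S},\ g_0\in\cP_{4S}.
\]
There are at most $q^{6S+2}$ pairs $(v,g_0)$. Each of them determines $a^{k-1}$ modulo $d/(d,v)$, a polynomial of degree at least $2h-2S\geq h$. By Lemma \ref{lem:roots}, it confines $a$ to at most $k^{\omega(d)}$ classes modulo a polynomial of degree at least $h/k$. Each class contains at most $q^{j+1-h/k}$ elements of $\cP_j$. Since $6S\leq h/(2k)$, we conclude that $|\cB|\leq3k^{\omega(d)}q^{j+3-h/(2k)}$.
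\end{proof}

\begin{proposition}\label{prop:B}
In the notation of (\ref{eq:knu}), we have $\langle B(\chi^\nu)\overline{B(\chi)}\rangle\ll1/n$.
\end{proposition}
\begin{proof}
If $1\leq\deg a\leq\theta n/2$, all the weights in $\beta_V(a)$ equal $1$, and so $\beta_V(a)=0$. Hence $B(\chi)=\sum_a\beta_V(a)\chi(a)$, where the sum runs over the monic $a$ prime to $Q$ with
\begin{equation}\label{eq:range}
\theta n/2<\deg a\leq(1-\theta)n.
\end{equation}
Also $|\beta_V(a)|\leq\tau(a)|a|^{-1/2}$, where $\tau$ is the divisor function.

Fix $d\mid Q$ with $\deg d>(1-\theta/2)n$, and fix two degrees $j,j'$ in the range (\ref{eq:range}). Let $\mathcal N$ be the set of pairs $(a,b)$ of monic polynomials prime to $Q$, of degrees $j$ and $j'$, with $a^\nu\equiv b\bmod d$. Each member of such a pair determines the other, so $|\mathcal N|\leq q^{\min(j,j')}$.

On the other hand, (\ref{eq:nuk}) shows that $b\equiv\zeta a^k\bmod d$ for some $\zeta\in G_\ell$. Apply Lemma \ref{lem:lines} to each $\zeta$, with $h=\theta n/2$ and degree $\max(j,j')$. By Lemma \ref{lem:kappa}(3) this gives
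\[
|\mathcal N|\lesssim q^{\max(j,j')-cn/k^3},\qquad c=\theta/32.
\]
The geometric mean of the two bounds is $|\mathcal N|\lesssim q^{(j+j')/2-cn/(2k^3)}$.

The sum of $\tau(a)^4$ over the monic $a$ of degree $j$ is at most $\binom{j+15}{15}q^j$. H\"older's inequality therefore gives
\[
\sum_{(a,b)\in\mathcal N}\frac{\tau(a)\tau(b)}{|ab|^{1/2}}\lesssim|\mathcal N|^{1/2}q^{-(j+j')/4}\lesssim q^{-cn/(4k^3)}.
\]
We sum this over $j$, $j'$ and the at most $2^\omega$ relevant $d$. The result follows from Lemmas \ref{lem:orth} and \ref{lem:meansq} together with (\ref{eq:phistar}) and (\ref{eq:negligible}).
\end{proof}

\subsection{Correlations of Gauss sums}
We will use Weil's bound in the following form \cite[Ch.\ II, \S2]{Schmidt}. Let $\F$ be a finite field of characteristic $p$, with a non-trivial additive character $\phi$ and any multiplicative character $\eta$. If $f\in\F[X]$ has degree $k$ prime to $p$, then
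\begin{equation}\label{eq:weil}
\Big|\sum_{y\in\F^\times}\eta(y)\phi(f(y))\Big|\leq k|\F|^{1/2}.
\end{equation}

Put
\[
\rho=\sum_{P\mid Q}\deg P,\qquad Q'=\prod_{P^e\|Q}P^{\lfloor e/2\rfloor},
\]
so that $\deg Q'\geq(n-\rho)/2$. For rational functions $x,x'$ whose numerators and denominators are prime to $Q$, define
\[
\cK(x,x')=\big\langle\epsilon(\chi^\nu)\chi^\nu(x)\,\overline{\epsilon(\chi)\chi(x')}\big\rangle.
\]

\begin{lemma}\label{lem:K}
We have
\[
\cK(x,x')\lesssim q^{-\Lambda},\qquad\Lambda:=\max\Big(\frac{\rho}{2},\frac{n}{3p^\sigma}\Big).
\]
Moreover $\cK(x,x')=0$ unless $x'/x$ is a $p^\sigma$-th power modulo $Q'$.
\end{lemma}
\begin{proof}
By the Chinese remainder theorem $\Psi=\prod_{P^e\|Q}\Psi_P$, where $\Psi_P$ is a character of $A/P^e$ which is non-trivial on every non-zero ideal. Opening the Gauss sums by (\ref{eq:gauss}), we find that $\varphi^*(Q)\cK(x,x')=\prod_P\cK_P$, where
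\[
\cK_P=|P|^{-e}\sum_{\chi\in\cX(P^e)}\ \sum_{y,y'\in(A/P^e)^\times}\chi(y^\nu)\bar\chi(y')\Psi_P(y/x-y'/x').
\]
We complete the sum over $\chi$. If $e\geq2$, the imprimitive characters contribute nothing, since for them the sum over $y'$ vanishes. If $e=1$, the trivial character contributes $|P|^{-1}$. Hence
\[
\cK_P=\frac{\varphi(P^e)}{|P|^e}\Sigma_P-\frac{\mathbf 1_{e=1}}{|P|},\qquad
\Sigma_P=\sum_{y\in(A/P^e)^\times}\Psi_P(y/x-y^\nu/x').
\]

Suppose that $e=1$. By (\ref{eq:nuk}), the phase is a polynomial of degree $k$ on each of the $g_P$ cosets of the subgroup of elements of order prime to $\ell$. Detecting each coset with multiplicative characters and applying (\ref{eq:weil}), we get $|\Sigma_P|\leq kg_P|P|^{1/2}$. Thus $|\cK_P|\leq2kg_P|P|^{1/2}$.

Suppose that $e\geq2$, and put $f=\lfloor e/2\rfloor$. We use the usual stationary phase argument. For $z\in P^{e-f}A/P^eA$ we have $z^2=0$, and so $(1+z)^\nu=1+z$. Replacing $y$ by $y(1+z)$ and averaging over $z$ restricts $\Sigma_P$ to the $y$ with
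\[
y^{\nu-1}\equiv x'/x\bmod P^f.
\]
By (\ref{eq:nuk}) there is no such $y$ unless $x'/x$ is a $p^\sigma$-th power modulo $P^f$, which proves the second assertion. By (\ref{eq:nuk}) and Lemma \ref{lem:roots}, the solutions lie in at most $kg_P$ classes modulo $P^{\lceil f/p^\sigma\rceil}$. Thus $|\cK_P|\leq kg_P|P|^{e-\lceil f/p^\sigma\rceil}$.

Since $f\geq e/3$ for $e\geq2$, in both cases we have
\[
|\cK_P|\leq2kg_P|P|^{e-\max(1/2,\,e/(3p^\sigma))}.
\]
Multiply over $P$ and use (\ref{eq:phistar}) and Lemma \ref{lem:kappa}(3).
\end{proof}

When $Q$ is highly ramified, the saving $\Lambda$ is small compared with the length of the mollifier. The following lemma shows that $\cK$ then has a correspondingly sparse support.

\begin{lemma}\label{lem:lift}
Let $Z$ be the set of $z=v_1/v_2\in\F_q(T)$, with $v_1,v_2$ prime to $Q$ and of degree at most $n/40$, which are $p^\sigma$-th powers modulo $Q'$. Then
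\[
|Z|\,q^{-\Lambda}\leq q^{2-n/(20k)}.
\]
\end{lemma}
\begin{proof}
Let $j$ be the largest integer in $[0,\sigma]$ such that $j=0$ or $p^{j-1}\rho\leq n/4$. We show by induction that every $z\in Z$ is a $p^j$-th power in $\F_q(T)$.

Suppose that $z=(w_1/w_2)^{p^m}$ with $0\leq m<j$ and $w_1,w_2$ coprime. Then $w_1,w_2$ are prime to $Q$ and have degree at most $n/(40p^m)$. Also $p^m\rho\leq n/4$, and in particular $\deg Q'\geq3n/8$. Choose $y\in A$ with $z\equiv y^{p^\sigma}\bmod Q'$. If $P^f\,\|\,Q'$, then
\[
v_P\big(w_1/w_2-y^{p^{\sigma-m}}\big)\geq f/p^m.
\]
As $m<\sigma$, differentiating with respect to $T$ gives $v_P(w_1'w_2-w_1w_2')\geq f/p^m-1$. So $w_1'w_2-w_1w_2'$ is divisible by a polynomial of degree at least
\[
\frac{\deg Q'}{p^m}-\rho\geq\frac{n}{8p^m}.
\]
Its own degree is less than $n/(20p^m)$, so it is zero. Hence $w_1/w_2$ is a $p$-th power, which completes the induction.

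It follows that $|Z|\leq q^{2+n/(20p^j)}$. On the other hand $\Lambda\geq n/(8p^j)$. This is clear if $j=\sigma$, and if $j<\sigma$ it follows from $p^j\rho>n/4$. Since $1/8-1/20>1/20$ and $p^j<k$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:D}
In the notation of (\ref{eq:knu}), we have $\langle D(\chi^\nu)\overline{D(\chi)}\rangle\ll1/n$.
\end{proposition}
\begin{proof}
Expanding the definition in Lemma \ref{lem:afe} gives
\[
D(\chi)=\epsilon(\chi)\sum_x\alpha(x)\chi(x),
\]
with coefficients $\alpha(x)$ independent of $\chi$. Here $x$ runs over the fractions $m/\xi$, where $m$ is monic, $m$ and $\xi$ are prime to $Q$, $\deg m\leq\theta n$ and $\deg\xi\leq4\theta n$. Each pair $(m,\xi)$ contributes $O(|m\xi|^{-1/2})$. If $x=m_0/\xi_0$ in lowest terms, then summing over the common factor gives $\alpha(x)\ll n|m_0\xi_0|^{-1/2}$. Hence $\sum_x|\alpha(x)|^2\ll n^4$.

For two such fractions, $x'/x$ is a quotient of polynomials of degree at most $5\theta n=n/40$. By Lemma \ref{lem:K}, $\cK(x,x')$ vanishes unless $x'/x\in Z$. By Lemmas \ref{lem:K} and \ref{lem:lift}, every row sum and every column sum of the matrix $(|\cK(x,x')|)$ is therefore $\lesssim q^{-n/(20k)}$. Using $2|\alpha(x)\alpha(x')|\leq|\alpha(x)|^2+|\alpha(x')|^2$, we obtain
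\[
\langle D(\chi^\nu)\overline{D(\chi)}\rangle=\sum_{x,x'}\alpha(x)\overline{\alpha(x')}\,\cK(x,x')\lesssim q^{-n/(20k)}.
\]
We conclude by (\ref{eq:negligible}).
\end{proof}

\subsection{Proof of the main theorem}
It remains to combine the two orthogonality estimates with Galois invariance.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $K$ be the largest integer with $\ell^{K-1}\leq\lambda^{1/4}$, so that $K\gg\log\lambda$. For a function $F$ on $\cX(Q)$ put
\[
F^\natural(\chi)=\frac1K\sum_{i=0}^{K-1}F(\chi^{\kappa^i}).
\]
Since $\chi\mapsto\chi^\kappa$ permutes $\cX(Q)$, expanding the square gives
\[
\langle|F^\natural|^2\rangle\leq\frac{\langle|F|^2\rangle}{K}+\max_{1\leq i<K}\big|\langle F(\chi^{\kappa^i})\overline{F(\chi)}\rangle\big|.
\]
By Lemma \ref{lem:meansq} and Propositions \ref{prop:B} and \ref{prop:D}, the right-hand side is $O(1/K+1/n)=O(1/\log\lambda)$ for $F=B$ and for $F=D$.

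Suppose that $L(s,\chi)=0$. By Lemma \ref{lem:kappa}(1) we have $L(s,\chi^{\kappa^i})=0$ for all $i$, and so (\ref{eq:afe}) gives
\[
B^\natural(\chi)+D^\natural(\chi)=-1.
\]
The proportion of such $\chi$ is thus at most $2\langle|B^\natural|^2\rangle+2\langle|D^\natural|^2\rangle\ll1/\log\lambda$.
\end{proof}

\section{On the order of vanishing}\label{sec:order}
Theorem \ref{thm:main} counts zeros without multiplicity, whereas ranks are governed by multiplicities. In this last section we check that the exceptional characters do not have many zeros, and we deduce Corollary \ref{cor:rank}.

\subsection{Multiplicities}
Write $r(\chi)=\ord_{z=s}L(z,\chi)$. The following is a standard application of the explicit formula.

\begin{proposition}\label{prop:order}
We have $\langle r(\chi)^2\rangle\ll1$.
\end{proposition}
\begin{proof}
Let $\chi\in\cX(Q)$, and put $\delta=1$ if $\chi$ is trivial on $\F_q^\times$ and $\delta=0$ otherwise. By Weil's Riemann hypothesis,
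\[
\sum_jc_j(\chi)X^j=(1-X)^\delta\prod_{i=1}^{n-1-\delta}(1-\alpha_iX),\qquad|\alpha_i|=q^{1/2}.
\]
Let $\Lambda_A(a)=\deg P$ if $a$ is a power of $P$, and $\Lambda_A(a)=0$ otherwise. Comparing with the Euler product gives
\[
\sum_i\alpha_i^j=-\delta-\sum_{a\in\cM,\ \deg a=j}\Lambda_A(a)\chi(a).
\]
Now $r(\chi)$ is the number of $i$ with $\alpha_iu=1$. With $J=\lceil n/2\rceil$ we therefore have
\[
r(\chi)\leq\sum_i\Big|\frac1J\sum_{j=0}^{J-1}(\alpha_iu)^j\Big|^2
\ll1+\frac1J\Big|\sum_{\substack{a\in\cM\\ \deg a<J}}\Big(1-\frac{\deg a}{J}\Big)\frac{\Lambda_A(a)\chi(a)}{|a|^s}\Big|.
\]
The sum of $\Lambda_A(a)^2/|a|$ over the monic $a$ of degree $j$ is at most $j$. By Lemma \ref{lem:orth}, the last term has mean square $\ll J^{-2}\sum_{j<J}j\ll1$.
\end{proof}

\subsection{Ranks over cyclotomic function fields}
Proposition \ref{prop:order} alone bounds the rank by $O([K_Q:\F_q(T)])$. The improvement comes from Theorem \ref{thm:main}.

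\begin{proof}[Proof of Corollary \ref{cor:rank}]
Theorem \ref{thm:main}, Proposition \ref{prop:order} and Cauchy--Schwarz give $\langle r(\chi)\rangle\ll(\log2\lambda)^{-1/2}$.

A non-trivial character modulo $Q$ is induced by a unique $\chi\in\cX(d)$ with $d\mid Q$. The two $L$-functions differ by Euler factors, which do not vanish on the critical line. The divisors with $\deg d\leq n/2$ contribute at most $n\tau(Q)|Q|^{1/2}=|Q|^{1/2+o(1)}$ to (\ref{eq:avord}), while $\varphi(Q)=|Q|^{1-o(1)}$. The other divisors satisfy $\deg d/\omega(d)\geq\lambda/2$. Applying the bound above to each of them and using $\sum_{d\mid Q}\varphi^*(d)=\varphi(Q)$ proves (\ref{eq:avord}).

The field $K_Q$ has constant field $\F_q$, and its Artin $L$-functions over $\F_q(T)$ are the Dirichlet $L$-functions modulo $Q$, up to Euler factors at the ramified places and at infinity \cite[Ch.\ 12]{Rosen}. Let $J_Q$ be the Jacobian of the corresponding curve. The multiplicity of $q^s$ as a Frobenius eigenvalue of $J_Q$ is then the left-hand side of (\ref{eq:avord}).

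We have $E(K_Q)/E(\F_q)\cong\Hom_{\F_q}(J_Q,E)$. By Tate's theorem \cite[Theorem 1]{Tate}, the rank of this group is $\sum_\alpha m_E(\alpha)m_{J_Q}(\alpha)$, where $m_E(\alpha)$ and $m_{J_Q}(\alpha)$ are the multiplicities of $\alpha$ as a Frobenius eigenvalue. It now suffices to apply (\ref{eq:avord}) to each of the finitely many eigenvalues $\alpha=q^s$ of $E$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AMPT} J.~C. Andrade, S.~J. Miller, K.~Pratt and M.-T. Trinh, \emph{Zeros of Dirichlet $L$-functions over function fields}, arXiv:1404.2435.
\bibitem{BzV} F.~Berta and S.~zur Verth, \emph{Non-vanishing of central values of $L$-functions with angular restrictions}, arXiv:2601.21642.
\bibitem{Chinta} G.~Chinta, \emph{Analytic ranks of elliptic curves over cyclotomic fields}, J. Reine Angew. Math. \textbf{544} (2002), 13--24.
\bibitem{Chowla} S.~Chowla, \emph{The Riemann hypothesis and Hilbert's tenth problem}, Gordon and Breach, New York, 1965.
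\bibitem{DFL} C.~David, A.~Florea and M.~Lal\'in, \emph{Nonvanishing of $L$-functions associated to fixed order characters over function fields}, arXiv:2506.07815.
\bibitem{DL} R.~Donepudi and W.~Li, \emph{Vanishing of Dirichlet $L$-functions at the central point over function fields}, arXiv:2012.15319.
\bibitem{DPC} B.~Durkan and A.~Pearce-Crump, \emph{Central non-vanishing of Dirichlet $L$-functions}, arXiv:2609.06167.
\bibitem{FKM} \'E.~Fouvry, E.~Kowalski and Ph.~Michel, \emph{Toroidal families and averages of $L$-functions, I}, arXiv:2303.11664.
\bibitem{GT} B.~Green and T.~Tao, \emph{Linear equations in primes}, Ann. of Math. (2) \textbf{171} (2010), 1753--1850.
\bibitem{HR} C.~P. Hughes and Z.~Rudnick, \emph{Linear statistics of low-lying zeros of $L$-functions}, Q. J. Math. \textbf{54} (2003), 309--333.
\bibitem{IS} H.~Iwaniec and P.~Sarnak, \emph{Dirichlet $L$-functions at the central point}, Number theory in progress, Vol.~2, de Gruyter, Berlin, 1999, 941--952.
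\bibitem{KS} N.~M. Katz and P.~Sarnak, \emph{Zeroes of zeta functions and symmetry}, Bull. Amer. Math. Soc. \textbf{36} (1999), 1--26.
\bibitem{KMN} R.~Khan, D.~Mili\'cevi\'c and H.~T. Ngo, \emph{Non-vanishing of Dirichlet $L$-functions in Galois orbits}, arXiv:1507.00111.
\bibitem{KPS} P.~Koymans, C.~Pagano and M.~Shusterman, \emph{Chowla's non-vanishing conjecture over $\F_q(T)$}, arXiv:2609.11855.
\bibitem{Li} W.~Li, \emph{Vanishing of hyperelliptic $L$-functions at the central point}, arXiv:1801.02873.
\bibitem{PT} V.~Pa\c{s}ol and G.~C. \c{T}urca\c{s}, \emph{Central nonvanishing of Dirichlet twists and stabilization in cyclotomic towers}, arXiv:2612.41574.
\bibitem{Rohrlich} D.~E. Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. \textbf{75} (1984), 409--423.
\bibitem{Rosen} M.~Rosen, \emph{Number theory in function fields}, Graduate Texts in Mathematics 210, Springer, 2002.
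\bibitem{Sawin} W.~Sawin, \emph{Square-root cancellation for sums of factorization functions over squarefree progressions in $\F_q[t]$}, arXiv:2102.09730.
\bibitem{Schmidt} W.~M. Schmidt, \emph{Equations over finite fields: an elementary approach}, Lecture Notes in Mathematics 536, Springer, 1976.
\bibitem{Shen} J.~Shen, \emph{Chowla's nonvanishing conjecture over global function fields of odd characteristic}, arXiv:2612.34089.
\bibitem{Tate} J.~Tate, \emph{Endomorphisms of abelian varieties over finite fields}, Invent. Math. \textbf{2} (1966), 134--144.
\end{thebibliography}

\end{document}
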